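# Unconditional stability and hp convergence of the energetic time-domain boundary element method

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of space-time Galerkin methods for retarded potentials rests on an exponential weight in time, which computations omit. We prove that the unweighted marching-on-in-time method is stable and convergent in two and three dimensions. The stability constant is independent of the final time, the time steps and the spatial spaces. The result covers every polynomial degree, piecewise smooth obstacles and screens, and acoustic, elastic and electromagnetic waves. For acoustic and elastic Dirichlet problems with Gevrey data, we also prove exponential convergence of the hp version on polygons, polyhedra and polyhedral screens.

## 1. Introduction

Galerkin methods for the retarded single layer equation $\mathcal V\phi=g$ use the form
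$$\int e^{-2\sigma t}\langle \partial_t\mathcal V\phi,\psi\rangle_\Gamma\,dt .$$
The theory takes $\sigma>0$. Computations take $\sigma=0$, which gives the *energetic* method; see [1, §7], [15, §3.2] and [20].

The paper of Aimi, Di Credico, Gimperlein and Stephan [1] illustrates the gap. It estimates best approximation errors for $\sigma>0$, on polygons and on two model geometries in three dimensions. It then computes with $\sigma=0$ and observes the predicted rates, as well as exponential convergence on geometric meshes. Its theorems do not cover the computed solutions.

**Previous results.**

* For $\sigma>0$, Bamberger and Ha-Duong [4] proved stability and convergence. Their theory was extended to elasticity in [5] and to Maxwell's equations in [21]. Coercivity holds in a weaker norm than continuity, and the constants degenerate as $\sigma\to0$.
* For $\sigma=0$, Aimi et al. [2] proved coercivity in one dimension, gave a partial analysis in two, and observed unconditional stability numerically. Discrete energy identities appear in [3], and the bilinear forms are studied in [11].
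* Steinbach and Urzúa-Torres [18] proved inf-sup conditions for the continuous problem. Discrete stability has been established in one space dimension [9, 19], most recently in October 2026 [10].
* Semidiscretization in space [14] and convolution quadrature [12] are well understood. Rieder [13] proved root-exponential convergence in time for a $p$-version of convolution quadrature. For the Galerkin method, the hp results [1, 8] are algebraic best approximation estimates.

I know of no earlier proof of uniform stability or convergence of the unweighted method on general surfaces in dimension two or three, even for piecewise constants in time. Theorems 1 and 2 below prove both, for all degrees. Theorem 3 proves exponential convergence.

**The idea.** For $\sigma=0$, the energy identity controls the wave only at the grid times. This is not enough. At certain resonant frequencies, a source whose time profile is the top Legendre polynomial leaves no energy at the end of the step and is invisible to every test function.

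We show that a distribution supported on a surface cannot concentrate near those frequencies (Section 4). A maximum principle for the Legendre moments of the wave then gives an inf-sup condition on one step (Section 5). The energy identity prevents the one-step constants from accumulating (Section 6). As in [14], we work with the wave that the density generates in free space.

## 2. Setting and results

### Surfaces

Let $d\in\{2,3\}$. A *patch* is, up to a rigid motion, the graph of a Lipschitz function $h$ over a cube $\mathcal C=[-\ell,\ell]^{d-1}$, where $h$ is $C^1$ away from $0$ and $(\rho,\theta)\mapsto\nabla h(\rho\theta)$ is uniformly continuous on $(0,1]\times\partial\mathcal C$. Thus $C^1$ graphs and circular cones are patches.

Throughout, $\Gamma$ is a compact subset of a finite union of patches. Edges, vertices, screens, junctions and trapping are allowed.

### Operators

Let $\mathcal D=\sum_jD_j\partial_j$ have constant real matrix coefficients. Put $D(\xi)=\sum_jD_j\xi_j$ and $A=\mathcal D^*\mathcal D$. We assume that each nonzero eigenvalue of $A(\xi)=D(\xi)^TD(\xi)$ equals $c^2|\xi|^2$, with $c$ in a fixed finite set of wave speeds.

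Write $H$ for vector-valued $L^2(\mathbb R^d)$, with norm $\|\cdot\|$, and let $V=\{v\in H:\mathcal Dv\in L^2\}$. For $\lambda>0$, the spaces $V$ and $V'$ carry the mutually dual norms
$$\|v\|_{1,\lambda}^2=\|\mathcal Dv\|^2+\lambda^2\|v\|^2,\qquad \|f\|_{-1,\lambda}=\|(A+\lambda^2)^{-1/2}f\| .$$
Let $X=\{f\in V':\operatorname{supp}f\subset\Gamma\}$.

A *density* is a piecewise $W^{1,1}$ function of time with values in $V'$. On an open interval $J$ we set
$$[f]_J=\sup_J\|f\|_{-1,2/|J|}+\operatorname{Var}_J f,$$
where the total variation is taken in the same norm.

The retarded potential $u_f$ solves $\ddot u+Au=f$ with zero initial data. We write $U=(\dot u,\mathcal Du)$, so that $\frac12\|U\|^2$ is the energy. Define
$$b_J(u,\psi)=\int_J\langle\psi,\dot u\rangle\,dt,$$
interpreted by integration by parts on each piece of the density $\psi$.

### The method

Take any grid $0=t_0<\dots<t_N=T$, with steps $I_n=(t_{n-1},t_n)$ and largest step length $\tau$. Take any degrees $p_n\le p$ and any finite-dimensional spaces $X_n\subset X$. Let $\mathbb X$ consist of the densities whose restriction to each $I_n$ lies in $\mathbb P_{p_n}(X_n)$, the $X_n$-valued polynomials of degree at most $p_n$.

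Given $w:(0,T)\to V$, the method finds $f_h\in\mathbb X$ such that
$$b_{(0,T)}(u_{f_h},\psi)=\int_0^T\langle\psi,w\rangle\,dt\qquad\text{for all }\psi\in\mathbb X. \tag{1}$$
Only the trace of $w$ enters. The system is block lower triangular. On a Lipschitz boundary or screen with normal $\nu$, it includes the following standard schemes.

**Dirichlet problems.** Let $\mathcal E=\nabla$ in acoustics. In isotropic elasticity with unit mass density, let $\mathcal E=\mathsf C^{1/2}\varepsilon$, where $\mathsf C$ is the Hooke tensor and $\varepsilon$ the strain. Take $\mathcal D=\mathcal E$ and $f=\phi\delta_\Gamma$ with $\phi(t)\in\widetilde H^{-1/2}(\Gamma)$. The left side of (1) is then $\int\langle\partial_t\mathcal V\phi_h,\psi\rangle dt$, as in [1].

**Neumann problems.** Let $y$ be the double layer potential with jump $\Psi$. Then
$$\mathcal Ey=s+E(\nu)\Psi\delta_\Gamma,\qquad \ddot y+\mathcal E^*s=0,$$
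where $s\in L^2$ and $E(\xi)$ is the coefficient matrix of $\mathcal E$. The field $u=-\int_0^ts$ satisfies $\mathcal E^*u=\dot y$ and
$$\ddot u+\mathcal E\mathcal E^*u=E(\nu)\dot\Psi\delta_\Gamma .$$
Take $\mathcal D=\mathcal E^*$ and $f=E(\nu)\dot\Psi\delta_\Gamma$. Since $E(\nu)^Ts$ is the traction, the left side of (1) is the hypersingular form $\int\langle\mathcal W\Psi_h,\dot\chi\rangle dt$. Here $\Psi_h$ and $\chi$ are continuous in time and of degree $p_n+1$. The case $p=0$ is the scheme of [15].

**Maxwell's equations.** Take $\mathcal D=\operatorname{curl}$, let $f$ be the surface current, and let $w$ be the incident electric field near $\Gamma$. The scattered electric field is $-\dot u$, and (1) is the electric field integral equation.

### Results

We measure both the wave and the density:
$$|||f|||=\max_{0\le t\le T}\|U_f(t)\|+\max_n\,[f]_{I_n}.$$
The letter $K$ denotes constants of the form $C^{p+1}$, where **$C$ depends only on $\Gamma$ and $\mathcal D$**.

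**Theorem 1 (stability).** *Let $w\in W^{1,1}(0,T;H)\cap L^1(0,T;V)$ and*
$$W=\max_{[0,T]}\|w\|+\int_0^T\big(\|\dot w\|+\|\mathcal Dw\|\big)\,dt .$$
*Then (1) has a unique solution, and*
$$|||f_h|||\le KW.$$
*If the right side of (1) is perturbed by a linear functional bounded by $\sum_n\rho_n[\psi]_{I_n}$, the same holds with $W+\sum_n\rho_n$ in place of $W$.*

Thus there is no CFL condition and no late-time growth, even if the step, the mesh and the degree change at every step.

**Theorem 2 (convergence).** *Let $f$ be a density that satisfies equation (1) for all $\psi\in\mathbb X$, as the exact solution does.*

*(a) If $\psi\in\mathbb X$ and $f-\psi=\eta+\zeta$ for densities $\eta,\zeta$, then*
$$|||f-f_h|||\le K\Big(\sum_n[\eta]_{I_n}+[\zeta]_{(0,T)}\Big).$$

*(b) Let $X_n=X_h$ and $p_n=p$ for all $n$, and let $f\in W^{p+1,1}(0,T;V')$ with $f(0)=0$. Then*
$$|||f-f_h|||\le K\Big(E_h+\frac{\tau^p}{p!}\int_0^T\|f^{(p+1)}\|_{-1,2/\tau}\,dt\Big),\qquad E_h=\int_0^T\inf_{\chi\in X_h}\|\dot f-\chi\|_{-1,2/T}\,dt .$$

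*(c) In the setting of (b), consider a Dirichlet problem on a smooth closed surface with $\phi\in C^\infty(\Gamma\times[0,T])$. Then*
$$|||f-f_h|||\le KE_h+C_{\phi,p,T}\,\tau^{p+1}.$$

The spatial error $E_h$ is a best approximation error in the static trace norm, with no negative power of $h$ or $\tau$. Spatial approximation rates for $\dot f$, such as those on graded meshes, therefore pass to the computed solution without loss.

The time error in (b) is $o(\tau^p)$ by dominated convergence, so the method converges even for $p=0$. Rates follow from two bounds, valid for $\lambda\ge1$ and $0\le s\le\frac12$:
$$\|\phi\delta_\Gamma\|_{-1,\lambda}\le C\lambda^{-s}\|\phi\|_{\widetilde H^{s-1/2}},\qquad \|E(\nu)\chi\delta_\Gamma\|_{-1,\lambda}\le C\lambda^{-1/2}\|\chi\|_{\widetilde H^{1/2}}.$$
The first is the dual of the multiplicative trace inequality. It gives $O(\tau^{p+s})$ for Dirichlet problems with that regularity. The second follows from Green's formula with a lifting of $\chi$ cut off at distance $1/\lambda$. It gives $O(\tau^{p+1/2})$ for Neumann problems.

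Our norm also dominates the classical one. Extend $f$ by zero after $T$ and take Laplace transforms. Since $\hat f=(s^2+A)\hat u$, Plancherel's theorem gives
$$\int_{\operatorname{Re}s=\sigma}\|\hat f(s)\|_{-1,|s|}^2\,|ds|\le\frac\pi\sigma|||f|||^2 .$$
For Dirichlet problems, the left side is equivalent to the square of the norm $\|\phi\|_{0,-1/2,\Gamma,*}$ used in [1].

For the last theorem, let $\Gamma$ be the boundary of a Lipschitz polygon or polyhedron, or a polygonal Lipschitz part of such a boundary. We use geometric meshes with $L$ layers.

* For $d=3$, triangulate $\Gamma$ and subdivide barycentrically. Parametrize each small triangle affinely by $\{0<y_2<y_1<1\}$, with an original vertex at $y=0$ and half an original edge on $y_2=0$. Cut along the lines $y_1=2^{-j}$ and $y_2=2^{-j}$ for $1\le j\le L$.
* For $d=2$, parametrize each half side by $0<y_2<1$, starting at the vertex, and cut at the points $2^{-j}$.

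**Theorem 3 (exponential convergence).** *Consider the acoustic or elastic Dirichlet equation $\mathcal V\phi=G|_\Gamma$, so that $w=\dot G$. Suppose $G$ vanishes for $t\le0$ and for large $|x|$, and that*
$$|\partial_{x,t}^\alpha G|\le C^{|\alpha|+1}|\alpha|!^\gamma$$
*for some $\gamma>1$ and all $\alpha$. Use discontinuous polynomials of degree $\lceil L^\gamma\rceil$ on the geometric mesh, $\lceil TL^{\gamma-1}\rceil$ equal time steps, and time degree $p=\lfloor\kappa L\rfloor$.*

*For every sufficiently small $\kappa>0$ there are $C,b>0$, independent of $L$, such that*
$$|||f-f_h|||\le C\exp\big(-b\,\mathcal N^{1/(d\gamma+d-1)}\big),\qquad \mathcal N=\dim\mathbb X .$$

**Scope.** We assume exact integration. We do not treat arbitrary Lipschitz surfaces, or trial spaces that force $f_h$ to be continuous in time. The exponential growth of $K$ in $p$, and the time rates on nonsmooth surfaces, are not claimed to be sharp.

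## 3. Energy estimates

**Lemma 4.** *Let $f,\psi$ be densities on an interval $J$ with left endpoint $a$. Let $\ddot u+Au=f$ with $(u,\dot u)(a)\in V\times H$. Then $u\in C(\bar J;V)\cap C^1(\bar J;H)$, and for $t\in\bar J$,*
$$\tfrac12\|U(t)\|^2-\tfrac12\|U(a)\|^2=b_{(a,t)}(u,f), \tag{2}$$
$$|b_{(a,t)}(u,\psi)|\le3[\psi]_J\max_J\|U\|, \tag{3}$$
$$\max_J\|U\|\le\|U(a)\|+6[f]_J. \tag{4}$$

*Proof.* Suppose first that the data have bounded spatial frequency support. Then (2) is the usual energy identity. For (3), integrate by parts with the primitive $u-u(a)$, and use
$$\|u(t)-u(a)\|_{1,2/|J|}\le\sqrt8\,\max_J\|U\|.$$
Together (2) and (3) give (4).

In general, truncate the data to $|\xi|\le R$. The truncations of $f$ converge in $[\cdot]_J$ by dominated convergence. By (4), the solutions converge in $C(\bar J;V)\cap C^1(\bar J;H)$, and the assertions pass to the limit. ∎

The same truncation justifies the other integrations by parts in time below.

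## 4. An uncertainty principle for surface distributions

Call a Borel set $S\subset(0,\infty)$ *$\delta$-thin* if $|S\cap(0,\mu)|\le\delta\mu$ for every $\mu>0$. This notion is invariant under dilation. The next result is in the spirit of the uncertainty principle for thin sets in [16]. It is the only point in the stability proof where the geometry is used.

**Proposition 5.** *There is $\delta_0=\delta_0(\Gamma,\mathcal D)>0$ with the following property. If $S$ is $\delta_0$-thin and $Q=\mathbf 1_S(\sqrt A)$, then*
$$\|Qf\|_{-1,\lambda}\le\|(1-Q)f\|_{-1,\lambda}\qquad\text{for all }f\in X,\ \lambda>0 .$$

We begin with a trace estimate. Write $\Sigma^r$ for the $r$-neighbourhood of a set $\Sigma$.

**Lemma 6.** *Let $\Sigma$ be a patch and $\epsilon>0$. There is $\delta>0$ such that the following holds for all $\mu>0$. If $S\subset(0,\mu)$, $|S|\le\delta\mu$, and $\hat v(\xi)=0$ unless $|\xi|\in S$, then*
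$$\int_\Sigma|v|^2\le\epsilon\mu\|v\|^2,\qquad \int_{\Sigma^r}|v|^2\le\epsilon r\mu\|v\|^2\quad(0<r\le1/\mu).$$

*Proof.* The one-dimensional Sobolev inequality on vertical lines, and Cauchy–Schwarz in frequency, give
$$\int_\Sigma|v|^2\le C\mu\|v\|^2,\qquad\|v\|_\infty^2\le C\delta\mu^d\|v\|^2. \tag{5}$$
These bounds also hold for all translates of $v$.

Fix $0<\kappa<1/4$. Cut $\mathcal C$ into finitely many convex cells $\{\rho\theta:\rho\in J,\ \theta\in q\}$, on each of which $\nabla h$ oscillates by at most $\kappa$. Here $J$ is an interval and $q$ is a segment of $\partial\mathcal C$, or a point if $d=2$. The part $\Sigma_j$ of $\Sigma$ over a cell has a unit vector $\nu_j$ with
$$|(x-x')\cdot\nu_j|\le\kappa|x-x'|\qquad(x,x'\in\Sigma_j). \tag{6}$$
There is $c_\kappa>0$ such that every ball $B(y,c_\kappa|y|)$ meets at most four cells.

Fix a real even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-2,2]$. On $\Sigma_j$ split $v=v_j'+v_j''$, where
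$$\widehat{v_j'}(\xi)=\chi\Big(\frac{\xi\cdot\nu_j}{\kappa\mu}\Big)\hat v(\xi).$$

*Transversal frequencies.* Let $T_j:L^2(\mathbb R^d)\to L^2(\Sigma_j)$ be the frequency projection onto $|\xi|\in S$, followed by $v\mapsto v_j''|_{\Sigma_j}$. The kernel of $T_jT_j^*$ at $z=x-x'$ is
$$(2\pi)^{-d}\int_S\rho^{d-1}\int_{\mathbb S^{d-1}}\Big(1-\chi\Big(\frac{\rho\,\theta\cdot\nu_j}{\kappa\mu}\Big)\Big)^2e^{i\rho\theta\cdot z}\,d\theta\,d\rho .$$
The amplitude vanishes unless $\rho\ge2\kappa\mu$ and $|\theta\cdot\nu_j|\ge2\kappa$. Its $\theta$-derivatives are bounded in terms of $\kappa$. By (6), the stationary points $\pm z/|z|$ lie at distance at least $\kappa$ from its support.

Integrating by parts $d$ times on the sphere bounds the kernel by $C_\kappa\delta\mu^d(1+\mu|z|)^{-d}$. Schur's test then gives
$$\sum_j\int_{\Sigma_j}|v_j''|^2\le C_\kappa\delta\mu\|v\|^2 .$$

*Tangential frequencies.* We have
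$$v_j'(x)=\int k(t)v(x-t\nu_j)\,dt,\qquad k(t)=\kappa\mu\,\check\chi(\kappa\mu t).$$
By (5) and Minkowski's inequality, we can choose $R=R(\kappa)$ so that the parts with $|t|>R/\mu$ have squared $L^2(\Sigma_j)$ norms summing to at most $\kappa\mu\|v\|^2$.

Discard the part of $\Sigma$ over $|y|\le3R/(c_\kappa\mu)$. By (5), the integral of $|v|^2$ over it is at most $C_\kappa\delta\mu\|v\|^2$.

Over what remains of $\Sigma_j$, form the tube $\mathcal T_j=\{x-t\nu_j:|t|\le R/\mu\}$. By the choice of $c_\kappa$, each point lies in at most four tubes. By (6), the projection of $\Sigma_j$ along $\nu_j$ has a 2-Lipschitz inverse. Since $\|k\|_{L^2}^2=C\kappa\mu$, Cauchy–Schwarz bounds the contribution of $|t|\le R/\mu$ by
$$C\kappa\mu\sum_j\int_{\mathcal T_j}|v|^2\le4C\kappa\mu\|v\|^2 .$$

Altogether $\int_\Sigma|v|^2\le(C\kappa+C_\kappa\delta)\mu\|v\|^2$, with $C$ independent of $\kappa$. Choosing $\kappa$ and then $\delta$ proves the first estimate.

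*Neighbourhoods.* If $r\le\ell$ and $z\in\Sigma^r$, then $\Sigma\cap B(z,2r)$ has surface measure at least $cr^{d-1}$. Hence
$$\int_{\Sigma^r}|v|^2\le Cr^{1-d}\int_{|a|<2r}\int_\Sigma|v(x+a)|^2\,dS_x\,da,$$
and we apply the first estimate to the translates. If $\ell<r\le1/\mu$, then $|\Sigma^r|\le Cr^d$, and (5) gives the bound $C\delta(r\mu)^d\|v\|^2\le C\delta r\mu\|v\|^2$. Decreasing $\delta$ completes the proof. ∎

*Proof of Proposition 5.* Let $H^1_\lambda$ be $H^1(\mathbb R^d)$ with squared norm $\|\nabla v\|^2+\lambda^2\|v\|^2$, and let $H^{-1}_\lambda$ be its dual. Put
$$S'=\{\rho:c\rho\in S\text{ for some wave speed }c\}.$$
This set is $C\delta_0$-thin. Given $\epsilon>0$, take $\delta_0$ small enough that Lemma 6 applies to every $S'\cap(0,\mu)$ on every patch covering $\Gamma$.

Let $v\in H^1$ have its frequencies in $\{|\xi|\in S'\}$. Set $\mu_k=2^k\lambda$ and write $v=\sum_{k\ge0}v_k$. Here $v_0$ has frequencies $|\xi|<\mu_0$, and $v_k$ has frequencies $\mu_{k-1}\le|\xi|<\mu_k$ for $k\ge1$. The numbers $\alpha_k=\mu_k\|v_k\|$ satisfy $\sum\alpha_k^2\le4\|v\|_{H^1_\lambda}^2$.

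Choose cutoffs $0\le\chi_k\le1$ that equal $1$ near $\Gamma$, are supported in $\Gamma^{1/\mu_k}$, and satisfy $|\nabla\chi_k|\le C\mu_k$. Put $z_k=\chi_kv_k$. For $j\le k$, Lemma 6 applied to $v_j$ and $\nabla v_j$ gives
$$\int_{\Gamma^{1/\mu_k}}\big(|\nabla z_j|^2+\lambda^2|z_j|^2\big)\le C\epsilon\,2^{j-k}\alpha_j^2 .$$
Therefore $|(z_j,z_k)_{H^1_\lambda}|\le C\epsilon\,2^{-|j-k|/2}\alpha_j\alpha_k$. So $z=\sum z_k$ converges, and $\|z\|_{H^1_\lambda}\le C\sqrt\epsilon\,\|v\|_{H^1_\lambda}$.

Every $f\in X$ lies in $H^{-1}$ and is supported in $\Gamma$, so $\langle f,v\rangle=\langle f,z\rangle$. By duality,
$$\|\mathbf 1_{S'}(\sqrt{-\Delta})f\|_{H^{-1}_\lambda}\le C\sqrt\epsilon\,\|f\|_{H^{-1}_\lambda}.$$
The matrix $\mathbf 1_S(\sqrt{A(\xi)})$ vanishes unless $|\xi|\in S'$, and $A(\xi)\ge c|\xi|^2$ on its range. Also $A(\xi)\le C|\xi|^2$ everywhere. Thus
$$\|Qf\|_{-1,\lambda}\le C\sqrt\epsilon\,\|f\|_{H^{-1}_\lambda}\le C'\sqrt\epsilon\,\|f\|_{-1,\lambda}.$$
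Choose $C'\sqrt\epsilon\le1/2$. The triangle inequality gives the proposition. ∎

## 5. One time step

**Proposition 7.** *Let $I$ be any bounded interval, $Y$ any subspace of $X$, and $f\in\mathbb P_p(Y)$. Let $\ddot u+Au=f$ on $I$, with zero data at the left endpoint. If*
$$|b_I(u,\psi)|\le\rho\,[\psi]_I\qquad\text{for all }\psi\in\mathbb P_p(Y),$$
*then $[f]_I\le K\rho$.*

### 5.1 Legendre moments

Put $a=|I|/2$. Map $I$ affinely onto $(-1,1)$, and replace $(u,\mathcal D,f,\psi)$ by $(u/a,a\mathcal D,af,a\psi)$. This preserves the equation, $U$, $b_I$ and $[\cdot]_I$. Proposition 5 holds with the same $\delta_0$, because it allows every $\lambda$ and thinness is invariant under dilation. The constants in this section depend only on $\delta_0$, so we may assume $I=(-1,1)$.

The equation becomes
$$\dot U=i\Omega U+(f,0),\qquad\Omega(\xi)=\begin{pmatrix}0&D(\xi)^T\\D(\xi)&0\end{pmatrix}.$$
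Let $P_k$ be the Legendre polynomials, with $P_k(1)=1$. Define
$$f_k=\int_IfP_k,\qquad U_k=(v_k,s_k)=\int_IUP_k,\qquad m_k=\int_I\dot UP_k=U(1)-\int_IUP_k' .$$
Then $f_k\in Y$, $m_k\in L^2$, and $v_k=u(1)-\int_I uP_k'\in V$.

Set $m_{-1}=m_0=U(1)$. The identities $P_0=P_1'$ and $(2k+1)P_k=P_{k+1}'-P_{k-1}'$ give, for $k\ge0$,
$$(2k+1)U_k=m_{k-1}-m_{k+1}. \tag{7}$$
The equation gives
$$m_k=i\Omega U_k+(f_k,0)=(f_k-\mathcal D^*s_k,\ \mathcal Dv_k). \tag{8}$$

### 5.2 The highest moment

Let $j_k$ denote the spherical Bessel functions, so that $\int_Ie^{i\omega t}P_k(t)\,dt=2i^kj_k(\omega)$. The functions $j_p$ and $j_{p+1}$ have no common positive zero.

**Lemma 8.** *For $\Lambda\ge4$ and every $p\ge0$, the set*
$$S=\{\omega>0:|j_{p+1}(\omega)|>\Lambda|j_p(\omega)|\}$$
*lies in $[p+1,\infty)$ and is $(8/\Lambda)$-thin.*

*Proof.* Use the Prüfer angle $\theta$, defined continuously by $\tan\theta=j_{p+1}/j_p$ and $\theta(0+)=0$. The recurrences
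$$j_p'=\frac p\omega j_p-j_{p+1},\qquad j_{p+1}'=j_p-\frac{p+2}\omega j_{p+1}$$
give
$$\theta'=1-\frac{p+1}\omega\sin2\theta .$$
For $\omega<p+1$, the right side is positive at $\theta=0$ and negative at $\theta=\pi/4$. Hence $0<\theta<\pi/4$ there, which proves the first claim.

For $\omega\ge p+1$ we have $0\le\theta'\le2$, and so $\theta(\omega)\le2\omega$. On $S$, the angle is within $1/\Lambda$ of $\pi/2+\pi\mathbb Z$, and therefore $\theta'\ge1/2$. Changing variables from $\omega$ to $\theta$ gives, for $\mu\ge p+1$,
$$|S\cap(0,\mu)|\le2\Big(\frac{2\mu}\pi+1\Big)\frac2\Lambda\le\frac{8\mu}\Lambda .\qquad∎$$

**Lemma 9.** *There is $C_0$, depending only on $\delta_0$, such that*
$$\|m_{p+1}\|\le C_0\big(\|m_p\|+\|m_{p-1}\|\big).$$

*Proof.* Take $\Lambda=\max(4,8/\delta_0)$ in Lemma 8. Put $Q=\mathbf 1_S(|\Omega|)$, $\lambda=p+1$ and $\alpha=\|m_p\|+\|m_{p-1}\|$.

Fix $\xi$ and project onto an eigenspace of $\Omega(\xi)$ with eigenvalue $\omega$. If $\omega\ne0$, the solution is a polynomial of degree at most $p$ plus $ze^{i\omega t}$, for some vector $z$. The derivative of the polynomial is orthogonal to $P_p$ and $P_{p+1}$. So the corresponding component of $m_k$ is
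$$2i^{k+1}\omega j_k(\omega)z\qquad(k=p,\ p+1).$$
If $\omega=0$, the component of $m_{p+1}$ vanishes. Consequently $\|(1-Q)m_{p+1}\|\le\Lambda\|m_p\|$. By (7),
$$\|(1-Q)U_p\|\le\Lambda\alpha/\lambda .$$

Write $\|g\|_*=\|(\Omega^2+\lambda^2)^{-1/2}g\|$. By (8),
$$\|(1-Q)(f_p,0)\|_*\le\|m_p\|/\lambda+\|(1-Q)U_p\|\le(\Lambda+1)\alpha/\lambda .$$
The operator $\Omega^2$ is block diagonal with first block $A$. Proposition 5 therefore gives the same bound for $\|Q(f_p,0)\|_*$.

On the range of $Q$ we have $|\Omega|\ge\lambda$. Using (8) again,
$$\|QU_p\|\le\sqrt2\,\|\Omega QU_p\|_*\le\sqrt2\,(\Lambda+2)\alpha/\lambda .$$
Finally, (7) gives $\|m_{p+1}\|\le\|m_{p-1}\|+2\lambda\|U_p\|\le C_0\alpha$. ∎

### 5.3 Proof of Proposition 7

Let $\mathcal F=\max_I\|f\|_{-1,1}$ and $r=(1+2p^2)\rho$. Markov's inequality gives
$$[\psi]_I\le(1+2p^2)\max_I\|\psi\|_{-1,1}\qquad(\psi\in\mathbb P_p(Y)).$$
Test the hypothesis with $f$, using (2), and with $P_kf_j$. This yields
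$$\|m_0\|^2\le2r\mathcal F,\qquad|\langle f_j,v_k\rangle|\le2r\mathcal F\quad(0\le j,k\le p). \tag{9}$$

By (8), the terms containing $\mathcal D$ cancel in the sum
$$\epsilon_k:=(m_{k-1},U_k)+(m_k,U_{k-1})=\langle f_{k-1},v_k\rangle+\langle f_k,v_{k-1}\rangle .$$
So $|\epsilon_k|\le4r\mathcal F$ for $1\le k\le p$.

Put $g_k=\|m_k\|^2$ and $\beta_k=(m_{k-1},m_{k+1})$. Substituting (7) into the definition of $\epsilon_k$ gives
$$(2k-1)(g_{k-1}-\beta_k)+(2k+1)(\beta_{k-1}-g_k)=(4k^2-1)\epsilon_k .$$
Summing these identities, we obtain for $1\le k\le p$
$$(2k+1)g_k+(2k-1)\beta_k=g_0+3\beta_0+4\sum_{j=1}^{k-1}\beta_j-\sum_{j=1}^k(4j^2-1)\epsilon_j. \tag{10}$$

Let $R=\max(5,3C_0)$. Choose $k\in\{0,\dots,p+1\}$ that maximizes $R^{-k}\|m_k\|$. We claim that
$$g_k\le16(p+1)^3r\mathcal F. \tag{11}$$

If $k=0$, this follows from (9).

If $k=p+1$, Lemma 9 gives $\|m_k\|\le\frac23\|m_k\|$, so $g_k=0$.

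Otherwise $1\le k\le p$, and maximality gives
$$|\beta_j|\le R^{2(j-k)}g_k\quad(1\le j\le k),\qquad|\beta_0|\le g_k/R,\qquad g_0\le g_k/R^2 .$$
The left side of (10) is then at least $2g_k$. The right side is at most
$$\Big(\frac1{R^2}+\frac3R+\frac4{R^2-1}\Big)g_k+16k^3r\mathcal F\le g_k+16k^3r\mathcal F .$$
This proves (11).

It follows that $m=\max_{j\le p+1}\|m_j\|$ satisfies
$$m^2\le16(p+1)^3R^{2p+2}r\mathcal F .$$
By (7) and (8), $\|f_j\|_{-1,1}\le\|m_j\|+\|U_j\|\le3m$ for $j\le p$. Since $f=\sum_{j\le p}(j+\frac12)f_jP_j$, we get $\mathcal F\le\frac32(p+1)^2m$. Hence
$$\mathcal F\le36(p+1)^7R^{2p+2}r .$$
Markov's inequality now gives $[f]_I\le K\rho$. ∎

**Corollary 10.** *Let $\ddot u+Au=\theta+\eta$ on $I_n$, where $\theta\in\mathbb P_{p_n}(X_n)$, $\eta$ is a density, and the initial data lie in $V\times H$. If $|b_{I_n}(u,\psi)|\le\rho[\psi]_{I_n}$ for all $\psi\in\mathbb P_{p_n}(X_n)$, then*
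$$[\theta]_{I_n}+\max_{I_n}\|U\|\le K\big(\|U(t_{n-1})\|+[\eta]_{I_n}+\rho\big).$$

*Proof.* Write $u=u^{(1)}+u^{(2)}$, where $u^{(1)}$ has source $\theta$ and zero data at $t_{n-1}$. By (4),
$$\max_{I_n}\|U^{(2)}\|\le\|U(t_{n-1})\|+6[\eta]_{I_n}.$$
By (3), Proposition 7 applies to $u^{(1)}$ with $\rho+3\max\|U^{(2)}\|$ in place of $\rho$. This bounds $[\theta]_{I_n}$, and (4) then bounds $U^{(1)}$. ∎

## 6. Stability and convergence

### Proof of Theorem 1

Proposition 7 with $\rho=0$ shows that each diagonal block of (1) is injective. So the system is uniquely solvable.

Write $u=u_{f_h}$ and
$$M=|||f_h|||,\qquad M_0=\max_n\|U(t_n)\|,\qquad W'=W+\sum_n\rho_n .$$
On each step,
$$\Big|\int_{I_n}\langle\psi,w\rangle\,dt\Big|\le[\psi]_{I_n}\int_{I_n}\Big(\|\mathcal Dw\|+\frac2{|I_n|}\|w\|\Big)dt\le2W[\psi]_{I_n}.$$
Corollary 10 therefore gives $M\le K(M_0+W')$.

Next test with $\mathbf 1_{(0,t_n)}f_h$, which belongs to $\mathbb X$. The left side is $\frac12\|U(t_n)\|^2$ by (2). Since $f_h=\ddot u+Au$,
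$$\int_0^{t_n}\langle f_h,w\rangle\,dt=(\dot u,w)(t_n)+\int_0^{t_n}\big((\mathcal Du,\mathcal Dw)-(\dot u,\dot w)\big)\,dt\le MW .$$
The perturbation contributes at most $M\sum\rho_n$. We have shown
$$M\le K(M_0+W'),\qquad M_0^2\le2MW'. \tag{12}$$
Young's inequality gives $M\le(2K^2+2K)W'$. ∎

### Proof of Theorem 2

**(a)** Let $e=f-f_h=(\psi-f_h)+\eta+\zeta$. Define $M$ and $M_0$ as above, with $e$ in place of $f_h$, and put
$$W'=3\Big(\sum_n[\eta]_{I_n}+[\zeta]_{(0,T)}\Big).$$
The form $b_{I_n}(u_e,\cdot)$ vanishes on $\mathbb P_{p_n}(X_n)$. Also $[\zeta]_{I_n}\le[\zeta]_{(0,T)}$, because $\|\cdot\|_{-1,\lambda}$ decreases in $\lambda$. Corollary 10 gives the first inequality in (12).

The second follows from (2), Galerkin orthogonality and (3):
$$\tfrac12\|U_e(t_n)\|^2=b_{(0,t_n)}(u_e,\eta)+b_{(0,t_n)}(u_e,\zeta)\le MW'. \tag{13}$$
Here (3) is applied step by step to $\eta$, and on the whole interval to $\zeta$. We conclude as before.

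**(b)** Let $\Pi$ be the $L^2$ projection in time onto piecewise polynomials of degree $p$. The Legendre expansion and Markov's inequality show that, on each step, the supremum and the variation of $\Pi z$ are at most $K$ times the supremum of $z$. This holds in any spatial norm.

Let $R_h$ be the orthogonal projection onto $X_h$ in $\|\cdot\|_{-1,2/T}$, and put $z=f-R_hf$. Apply (a) with
$$\psi=\Pi R_hf,\qquad\eta=f-\Pi f,\qquad\zeta=\Pi z .$$
Comparing $f$ with its Taylor polynomial gives
$$[\eta]_{I_n}\le K\frac{\tau^p}{p!}\int_{I_n}\|f^{(p+1)}\|_{-1,2/\tau}\,dt .$$
On $I_n$ we have $\zeta=z(t_{n-1})+\Pi(z-z(t_{n-1}))$. Sum the variations, including the jumps, and use $z(0)=0$. This gives
$$[\zeta]_{(0,T)}\le K\int_0^T\|\dot z\|_{-1,2/T}\,dt=KE_h .$$

**(c)** Keep the splitting from (b). Now $\max_n[\eta]_{I_n}\le C\tau^{p+1}$. By Corollary 10 and (13), it suffices to prove
$$b_{(0,t_n)}(u_e,\eta)\le C\tau^{p+1}M. \tag{14}$$
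We do so by approximating the potential of $\eta$ by waves that leave $\Gamma$ in the normal direction.

Let $\varrho$ be the signed distance to $\Gamma$. Extend $\phi$ smoothly, with support in a tubular neighbourhood where $\varrho$ is smooth. Put $\varphi=\phi-\Pi\phi$, so that $\eta=\varphi\delta_\Gamma$. Let $\Phi=\int_0^t\varphi$, extended by zero for $t<0$. Both functions, and their spatial derivatives up to order two, are uniformly $O(\tau^{p+1})$.

Write $A(\nabla\varrho)=\sum_cc^2\pi_c(x)$, where the $\pi_c$ are smooth orthogonal projections summing to the identity. Define
$$z(x,t)=\sum_c\frac1{2c}\,\pi_c(x)\,\Phi\Big(x,t-\frac{|\varrho(x)|}c\Big).$$
Away from $\Gamma$, the terms of $\ddot z+Az$ that contain $\partial_t^2\Phi$ cancel. Across $\Gamma$, the function $z$ is continuous and its normal derivative jumps by $-\sum_cc^{-2}\pi_c\varphi=-A(\nu)^{-1}\varphi$. Thus, with $Z=(\dot z,\mathcal Dz)$,
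$$\ddot z+Az=\eta+F,\qquad\|F(t)\|+\|Z(t)\|\le C\tau^{p+1}.$$
Mollifying $\varphi$ in time justifies this computation despite its jumps.

The polarized energy identity reads
$$b_{(0,t_n)}(u_e,\eta)=(U_e,Z)(t_n)-\int_0^{t_n}(F,\dot u_e)\,dt-b_{(0,t_n)}(z,e).$$
On $\Gamma$ we have $\dot z=\frac12A(\nu)^{-1/2}\varphi$, which is orthogonal to $\mathbb P_p$ on every step. Since $e-\eta$ is a piecewise polynomial of degree $p$ in time,
$$b_{(0,t_n)}(z,e)=\frac12\int_0^{t_n}\!\!\int_\Gamma\varphi\cdot A(\nu)^{-1/2}\varphi\ \ge0 .$$
This proves (14). ∎

## 7. Proof of Theorem 3

We write the proof for $d=3$. For $d=2$, omit the variable $y_1$ and the derivatives along the edge. Constants may now depend on $G$ and $T$. All bounds are uniform in $t\in[0,T]$.

**Step 1: regularity in time.** Put $F=-\ddot G-AG$. Let $z$ solve $\ddot z+Az=F$ off $\Gamma$, with values in $H_0^1(\mathbb R^d\setminus\Gamma)$ and zero initial data. The energy estimate for each time derivative gives
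$$\|\partial_t^jz\|_{H^1}\le C^{j+1}j!^\gamma. \tag{15}$$
The exact potential is $u=z+G$, and its density is
$$f=\phi\delta_\Gamma=\ddot z+Az-F. \tag{16}$$
In particular, $\|\partial_t^jf\|_{H^{-1}}\le C^{j+1}j!^\gamma$.

**Step 2: the density near the edges.** The trace $H^{1+s}(\mathbb R^d)\to H^{1/2+s}(\Gamma)$ is bounded for $|s|<1/2$ [6]. So is the operator
$$\mathcal V_1=\operatorname{tr}(A+1)^{-1}\operatorname{tr}^*:\widetilde H^{s-1/2}(\Gamma)\to H^{s+1/2}(\Gamma).$$
It is coercive, and hence invertible, at $s=0$. By Šneĭberg's theorem [17], invertibility of a bounded operator between complex interpolation scales is an open condition on the parameter. So $\mathcal V_1$ is invertible for some $s\in(0,1/2)$.

The function $\mathcal V_1\dot\phi$ is the trace of $\dot G-(A+1)^{-1}(\dot u-\partial_t^3u)$, which is bounded in $H^2$. Hence $\dot\phi$ is bounded in $\widetilde H^{s-1/2}(\Gamma)$.

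Let $\omega_r\subset\Gamma$ be the union of the strips $\{y_2<r\}$. For $0\le a<1/2$, the $H^a(\Gamma)$ norm is equivalent to the sum of the norms on the faces, and indicators of half-planes are uniformly bounded multipliers. So for $\|v\|_{H^{1/2}(\Gamma)}\le1$,
$$\|\mathbf 1_{\omega_r}v\|_{H^{(1-s)/2}}\le C,\qquad\|\mathbf 1_{\omega_r}v\|_{L^2}\le Cr^{1/4},$$
where the second bound uses $H^{1/2}\subset L^4$. Interpolating to $H^{1/2-s}$ and dualizing gives $\epsilon>0$ with
$$\|\mathbf 1_{\omega_r}\dot\phi\|_{\widetilde H^{-1/2}}\le Cr^\epsilon. \tag{17}$$

**Step 3: the density away from the edges.** We show that, for some $C_1$ and all $k,l\ge0$,
$$|\partial_{y_1}^k\partial_{y_2}^l\dot\phi(y)|\le C^{k+l+1}(k+l)!^\gamma\,y_1^{-k}\,y_2^{-l-C_1}. \tag{18}$$
We use the classical method of nested balls, in the anisotropic form familiar from elliptic problems [7]. Only derivatives tangent to $\Gamma$ are needed.

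Let $x$ be the point with coordinates $y$. In its original triangle, $x$ has barycentric coordinates at least $1/3$, at least $y_1/3$, and equal to $y_2/3$. So there is a fixed $c>0$ with two properties:

* In $B(x,cy_1)$, the set $\Gamma$ agrees with a union of half-planes bounded by the edge line $y_2=0$.
* In $B(x,cy_2)$, it is a flat disk.

Suppose $v\in H^1_{\rm loc}(B)$ vanishes on $\Gamma$ and satisfies $Av=g$ in $B\setminus\Gamma$. Let $B'$ be the concentric ball whose radius is smaller by $h$. Testing with a squared cutoff times $v$, and using Korn's inequality in the elastic case, gives Caccioppoli's inequality
$$\|\nabla v\|_{L^2(B')}\le C\big(h^{-1}\|v\|_{L^2(B)}+h\|g\|_{L^2(B)}\big). \tag{19}$$
Suppose also that $\Gamma$ is invariant in a direction $e$ within $B$, and that $\partial_eg\in L^2_{\rm loc}$. Applying (19) to difference quotients shows that $\partial_ev$ lies in $H^1_{\rm loc}(B)$, vanishes on $\Gamma$, and solves the differentiated equation.

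Put $n=k+l+4$ and $\Lambda=C_2n^\gamma$. For large fixed $C_2$ we have $n/\Lambda\le c/4$ and, by (15),
$$\|\partial_t^jz\|\le C\Lambda^j,\qquad\|\partial^\alpha F\|\le C\Lambda^{|\alpha|}\qquad(j,|\alpha|\le2n+3).$$
Differentiate $z$ successively, reducing the radius of the ball by $h_i$ at the $i$-th derivative:

1. Starting in $B(x,cy_1)$, take $k$ derivatives in the $y_1$ direction, with $h_i=y_1/\Lambda$.
2. Pass to $B(x,cy_2/2)$. Take $l$ derivatives in the $y_2$ direction, and up to four more in either direction, with $h_i=y_2/\Lambda$.

Let $z_i$ and $B_i$ be the function and the ball after $i$ derivatives. Every $B_i$ contains $B(x,cy_2/4)$. We claim that
$$\|\partial_t^jz_i\|_{L^2(B_i)}\le\frac{C^{i+1}\Lambda^j}{h_1\cdots h_i}\qquad(j+2i\le2n+3).$$
This holds for $i=0$. For the induction step, apply (19) to $v=\partial_t^jz_{i-1}$. Then $g$ is the corresponding derivative of $F$ minus $\partial_t^{j+2}z_{i-1}$. The inequalities $h_i\Lambda^2\le h_i^{-1}$ and $\Lambda\le h_i^{-1}$ close the induction.

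By (16), $\dot f=\partial_t^3z+A\dot z-\dot F$. So the corresponding tangential derivatives of $\dot f$ are bounded in $H^{-2}(B(x,cy_2/4))$ by
$$C^n\Lambda^{n+3}y_1^{-k}y_2^{-l-4}.$$
Test with a function on the face times a cutoff in the normal variable. This gives the same bound for the derivatives of $\dot\phi$ in $H^{-2}$ of a smaller disk, up to a fixed power of $y_2^{-1}$. The four additional derivatives give an $H^2$ bound, and hence a pointwise bound at $x$, at the cost of another fixed power. Since $\Lambda^{n+3}\le C^{k+l+1}(k+l)!^\gamma$, this proves (18).

**Step 4: spatial approximation.** We use a standard fact. On a fixed square or triangle, if $|\partial^\alpha g|\le C^{|\alpha|+1}|\alpha|!^\gamma$, then the $L^2$ distance from $g$ to the polynomials of degree $q$ is at most $C'\exp(-b'q^{1/\gamma})$.

To see this, recall that the orthogonal polynomials of degree $n$ are eigenfunctions of a symmetric second-order operator with polynomial coefficients, with eigenvalues at least $n^2/2$. On the square this is the sum of two Legendre operators; for the triangle see [22]. Applying the operator $j$ times bounds the distance by $C^{j+1}(2j)!^\gamma q^{-2j}$. Now take $j$ to be a small multiple of $q^{1/\gamma}$.

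Let $L'\le L$ be an integer. Every mesh cell outside $\omega_{2^{-L'}}$ is a dyadic rectangle or half of a dyadic square, with side lengths comparable to $y_1$ and $y_2$. By (18), the fact above applies on each rescaled cell, with an extra factor $2^{C_1L'}$. On $\omega_{2^{-L'}}$, approximate $\dot\phi$ by zero and use (17). With $q=\lceil L^\gamma\rceil$ this gives
$$E_h\le C\big(2^{C_1L'}e^{-b'L}+2^{-\epsilon L'}\big).$$
Take $L'$ to be the integer part of a sufficiently small multiple of $L$. Then $E_h\le Ce^{-b_0L}$, where $b_0>0$ does not depend on $\kappa$.

**Step 5: conclusion.** We have $\tau\le L^{1-\gamma}$ and $p=\lfloor\kappa L\rfloor$. Theorem 2(b), with Steps 1 and 4, gives
$$|||f-f_h|||\le C_3^{p+1}\Big(e^{-b_0L}+(\tau p^{\gamma-1})^p\Big)\le C_3\Big(C_3^{\kappa L}e^{-b_0L}+(C_3\kappa^{\gamma-1})^p\Big),$$
with $C_3\ge1$ independent of $\kappa$ and $L$. For small $\kappa$, both terms decay exponentially in $L$.

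There are $O(L^\gamma)$ unknowns in time and $O(L^{(\gamma+1)(d-1)})$ in space. Hence $\mathcal N\le CL^{d\gamma+d-1}$, and the theorem follows. ∎

## References

1. A. Aimi, G. Di Credico, H. Gimperlein, E. P. Stephan, *Higher-order time domain boundary elements for elastodynamics: graded meshes and hp versions*, arXiv:2305.00772.
2. A. Aimi, M. Diligenti, C. Guardasoni, I. Mazzieri, S. Panizzi, *An energy approach to space-time Galerkin BEM for wave propagation problems*, Int. J. Numer. Methods Eng. 80 (2009), 1196–1240.
3. T. Abboud, P. Joly, J. Rodríguez, I. Terrasse, *Coupling discontinuous Galerkin methods and retarded potentials for transient wave propagation on unbounded domains*, J. Comput. Phys. 230 (2011).
4. A. Bamberger, T. Ha-Duong, *Formulation variationnelle espace-temps pour le calcul par potentiel retardé de la diffraction d'une onde acoustique*, Math. Methods Appl. Sci. 8 (1986).
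5. E. Bécache, T. Ha-Duong, *A space-time variational formulation for the boundary integral equation in a 2D elastic crack problem*, RAIRO Modél. Math. Anal. Numér. 28 (1994).
6. M. Costabel, *Boundary integral operators on Lipschitz domains: elementary results*, SIAM J. Math. Anal. 19 (1988).
7. M. Costabel, M. Dauge, S. Nicaise, *Analytic regularity for linear elliptic systems in polygons and polyhedra*, Math. Models Methods Appl. Sci. 22 (2012).
8. H. Gimperlein, C. Özdemir, D. Stark, E. P. Stephan, *hp-version time domain boundary elements for the wave equation on quasi-uniform meshes*, arXiv:1811.01595.
9. D. Hoonhout, R. Löscher, O. Steinbach, C. Urzúa-Torres, *Stable least-squares space-time boundary element methods for the wave equation*, arXiv:2312.12547.
10. D. Hoonhout, R. Löscher, C. Urzúa-Torres, *Stability analysis of boundary element methods for the wave equation: the weakly singular operator in 1d*, arXiv:2610.29795.
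11. P. Joly, J. Rodríguez, *Mathematical aspects of variational boundary integral equations for time dependent wave propagation*, J. Integral Equations Appl. 29 (2017), 137–187.
12. C. Lubich, *On the multistep time discretization of linear initial-boundary value problems and their boundary integral equations*, Numer. Math. 67 (1994).
13. A. Rieder, *A p-version of convolution quadrature in wave propagation*, arXiv:2402.17712.
14. F.-J. Sayas, *Energy estimates for Galerkin semidiscretizations of time domain boundary integral equations*, arXiv:1109.6826.
15. S. Schneider, C. Özdemir, H. Gimperlein, K. Urban, B. Graf, *A stable boundary element method for reliable long-time industrial sound emission*, arXiv:2607.02308.
16. C. Shubin, R. Vakilian, T. Wolff, *Some harmonic analysis questions suggested by Anderson–Bernoulli models*, Geom. Funct. Anal. 8 (1998).
17. I. Ya. Šneĭberg, *Spectral properties of linear operators in interpolation families of Banach spaces*, Mat. Issled. 9 (1974).
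18. O. Steinbach, C. Urzúa-Torres, *A new approach to space-time boundary integral equations for the wave equation*, arXiv:2105.06800.
19. O. Steinbach, C. Urzúa-Torres, M. Zank, *Towards coercive boundary element methods for the wave equation*, arXiv:2106.01646.
20. J. Tausch, *Space-time Galerkin boundary element method for the wave equation*, arXiv:2608.15292.
21. I. Terrasse, *Résolution mathématique et numérique des équations de Maxwell instationnaires par une méthode de potentiels retardés*, thesis, École Polytechnique, 1993.
22. D. Braess, C. Schwab, *Approximation on simplices with respect to weighted Sobolev norms*, J. Approx. Theory 103 (2000).
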